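\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qn}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title{Polynomial Freiman--Ruzsa bounds for non-degenerate sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Polynomial Freiman--Ruzsa (PFR) Conjecture for sets of integers that are non-degenerate in the sense of van Hintum and Keevash. If $A\subset\Z$ has doubling at most $2^{d+s}$ and is non-degenerate in dimension $d$, then $A$ is covered by $e^{O(d+s\log s)}$ translates of a convex progression of dimension $d+O(s\log s)$ and size $e^{O(d+s\log s)}\#A$. These are the bounds predicted by PFR whenever $s=O(d/\log d)$. The analogous statement in $\R^k$ needs no non-degeneracy assumption.

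Both results come from a splitting theorem with polynomial bounds. If $A\subset\R^k$ has $|A+A|\le 2^kL|A|$, then up to factors $e^{O(k)}$ it is the product of a parallelotope and a section of $A$ of dimension $O(\log L)$. The case $L=1$ is Milman's $M$-ellipsoid theorem. The proof rests on a monotonicity formula for entropic doubling under Gaussian noise.
\end{abstract}

\maketitle

\section{Introduction}

Freiman's Theorem describes sets of integers of bounded doubling by progressions of bounded dimension. The \emph{Polynomial Freiman--Ruzsa Conjecture} predicts its optimal quantitative form. It asserts that if $\#(A+A)\le e^{O(d)}\#A$ then $A\subset F+P$ for a convex progression $P$, with three bounds:
\[ \dim P=O(d),\qquad \#F\le e^{O(d)},\qquad \#P\le e^{O(d)}\#A. \]
Gowers, Green, Manners and Tao \cite{GGMT} proved the analogue in $\mathbb{F}_2^n$. By \cite{GMT}, this implies the `weak PFR' theorem, which controls the dimension of a large part of any set of small doubling in $\Z^N$, but gives no progression of controlled size. Raghavan \cite{Rag}, improving on Sanders \cite{San}, obtained all three bounds with $O(d\log d)$ in place of $O(d)$. A logarithmic loss is necessary if one insists on generalised arithmetic progressions \cite{LR}.

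Van Hintum and Keevash \cite{HK} proposed approaching the conjecture through sets whose dimension is as large as their doubling permits. For these they found very precise bounds on $\#F$, with a progression of size $O_d(\#A)$, and raised the problem of a polynomial bound on the size \cite[Section 12]{HK}. We obtain all three polynomial bounds, and allow the dimension to fall short of the maximum by $d/\log d$. The conjecture for arbitrary sets remains open. The paper has two themes.

\medskip
\emph{Theme 1: Splitting}. Write the doubling of a $k$-dimensional set as $2^kL$. The factor $2^k$ is forced by the Brunn--Minkowski inequality, and only $L$ leaves room for arithmetic structure. We show that the two factors can be separated at polynomial cost, so that Freiman's Theorem is needed only for a set of doubling $(2L)^{O(1)}$.

\medskip
\emph{Theme 2: Resolution}. We view a set through Gaussian noise, and optimise over the covariance of the noise. At each resolution the set has a doubling and a local dimension. The doubling always bounds the local dimension, and small $L$ gives a converse. Two choices of the covariance then halve the dimension of the problem.

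\subsection{Overview and notation}

We write $\#$ for cardinality and $|\cdot|$ for measure. Logarithms are natural, and implied constants are absolute unless subscripts indicate otherwise. A \emph{convex progression} of dimension $r$ in an abelian group is a set $\phi(C\cap\Z^r)$, where $C=-C\subset\R^r$ is a convex body and $\phi$ is a homomorphism. Its sum with a finite subgroup is a \emph{convex coset progression}. A \emph{$d$-GAP} is a generalised arithmetic progression of dimension at most $d$. We do not require progressions to be proper.

Following \cite{HK}, a finite set $A\subset\Z$ is \emph{$(d,t)$-non-degenerate} if it lies in no set $F+P$ with $\#F\le t$, $P$ a $(d-1)$-GAP and $\#(F+P)<t\#A$.

\subsection{Non-degenerate sets satisfy PFR}

\begin{thm}\label{thm:Z}
For all $d\ge1$ and $s\ge2$ there is $t$ such that the following holds. If $A\subset\Z$ is $(d,t)$-non-degenerate and $\#(A+A)\le2^{d+s}\#A$, then $A\subset F+P$ for a convex progression $P$ with
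\[ \dim P\le d+O(s\log s),\qquad \#F+\frac{\#P}{\#A}\le e^{O(d+s\log s)}. \]
In particular, $A$ satisfies the conclusion of PFR if $s=O(d/\log 2d)$.
\end{thm}

The main results of \cite{HK} concern doubling below $2^{d+1}$, where we obtain dimension $d+O(1)$. For larger $s$ their number of translates is doubly exponential in $s$ \cite[Theorem 7.2]{HK}. Their Conjecture 12.2, as printed, asks for polynomial bounds only below the Brunn--Minkowski threshold, where these follow from their own stability theorem \cite[Theorem 8.2]{HK}. The content of Theorem \ref{thm:Z} is that such bounds persist far above the threshold.

Our $t$ is very large, as it comes from a removal lemma. Its only role is to supply the following explicit hypothesis.

\begin{thm}\label{thm:cube}
Let $A\subset\Z^N$ be finite, let $v_1,\dots,v_d\in\Z^N$ be linearly independent, and put $C=\{0,v_1\}+\dots+\{0,v_d\}$. If $\#(A+A+C)\le2^{d+s}\#A$ with $s\ge2$, then the conclusion of Theorem \ref{thm:Z} holds.
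\end{thm}

\subsection{In Euclidean space no further assumption is needed}

From now on, subsets of $\R^k$ called $A$ or $B$ are compact and of positive measure.

\begin{thm}\label{thm:R}
If $A\subset\R^k$ has $|A+A|\le2^{k+s}|A|$ with $s\ge2$, then $A\subset F+P+Q$, where $Q=-Q$ is a parallelotope, $P$ is a convex progression of dimension $O(s\log s)$, and
\[ \#F+\frac{\#P\cdot|Q|}{|A|}\le e^{O(k+s\log s)}. \]
\end{thm}

Thus PFR holds in $\R^k$ for doubling up to $2^{k+k/\log k}$. The factor $\log s$ enters only through \cite{Rag}, and removing it is equivalent to the full conjecture (Example \ref{ex:PFR}). We can also insist on the optimal discrete dimension. This makes the dependence on $k$ in the continuous Freiman theorem \cite[Theorem 4.1]{HK} exponential, which is best possible.

\begin{cor}\label{cor:rank}
Let $d\ge0$ be an integer and $\eps\in(0,1)$. If $A\subset\R^k$ has $|A+A|\le(2-\eps)2^{k+d}|A|$, then $A\subset F+P+Q$, where $P$ is a $d$-GAP, $Q$ is a parallelotope and $\#F+\#P\cdot|Q|/|A|\le e^{O(k)}O_{d,\eps}(1)$.
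\end{cor}

\subsection{All but a few directions split off}

For the discrete applications we work in $\R^k\times G$, where $G$ is any discrete abelian group with counting measure. Linear maps act on the first factor only.

\begin{thm}\label{thm:split}
Let $L\ge1$, $\eps\in(0,1)$, and let $A\subset\R^k\times G$ be compact with $0<|A+A|\le2^kL|A|$. After an invertible linear change of coordinates, there are $v\le100\log L$ and a section $A_0=\{x\in\R^v\times G:(w,x)\in A\}$, where $w\in\R^{k-v}$, such that
\begin{itemize}
\item $|A_0+A_0|\le(1-\eps)^{-1}2^vL|A_0|$,
\item $0<|A_0|\le e^{O(k)}|A|$, and
\item $A$ is covered by $e^{O(k)}/\eps$ translates of $[-1,1]^{k-v}\times(A_0-A_0)$.
\end{itemize}
\end{thm}

A convex body has $L=1$, so $v=0$. As a cube and a ball of equal volume cover each other with $e^{O(k)}$ translates, we recover Milman's theorem \cite{Mil}, which our proof does not use. Milman's theorem was previously extended to quasi-convex bodies (see \cite{LMP}) and given an entropic form in \cite{BM}. Those settings exclude arithmetic structure, which here is present and has to be confined to $A_0$.

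\section{Resolution and local dimension}\label{sec:overview}

In this section we state the technical results and show how they fit together. We write $H$ for discrete entropy, $h$ for entropy relative to the measure on $\R^k\times G$, and $I$ for mutual information. All our random variables, apart from Gaussian noise, have compact support. We call one \emph{regular} if it also has a bounded density.

Let $X=(U,g)$ take values in $\R^k\times G$. Let $X'$ be an independent copy, and $Z$ an independent standard Gaussian in $\R^k$, added to the first coordinate. Define
\begin{align*}
\HH(X)&=h(X+Z)-h(Z)=I(X;X+Z),\\
\DD(X)&=\HH(X+X')-\HH(X)=I(X';X'+X+Z),\\
M(X)&=\E\Cov(U\mid X+Z)=\E\Cov(Z\mid X+Z),\qquad \ld(X)=\tr M(X).
\end{align*}
The first two are the entropy and the doubling at unit resolution. We have $0\preceq M(X)\preceq \mathrm{Id}$. One should think of an eigenvalue near $1$ as a direction in which $X$ looks continuous, and of $\ld(X)$ as a \emph{local dimension}. We change the resolution by replacing $X$ with $TX$ for a linear map $T$. The three scalar quantities then depend only on $T^{\top}T$.

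The engine of the paper is the following monotonicity formula for
\[ \Psi(X)=8\DD(X)-\ld(X). \]

\begin{thm}\label{thm:mono}
Let $R\succeq0$, $X_t=(\mathrm{Id}+tR)^{1/2}X$ and $M=M(X)$. Then
\[ \frac{d}{dt}\Psi(X_t)\Big|_{t=0}\ge\tr\big(R(M-M^2)\big). \]
Moreover $\Psi(X)\ge0$, that is, $\ld(X)\le8\DD(X)$.
\end{thm}

So when the doubling is small, $M$ is close to a projection at most resolutions. This is in the spirit of Hochman's inverse theorem \cite{Hoc}, with linear and dimension-free bounds. We use it through two penalised optimisation problems, a device suggested by \cite{GGMT}. The first adds noise until the local dimension is small, at little cost in entropy.

\begin{lem}\label{lem:inner}
Let $X$ be regular, $\theta\in(0,1)$, and $\DD(TX)\le D$ for all $T$. There is an invertible $T$ with $\ld(TX)\le\theta k$ and $h(TX+Z)\le h(TX)+4D/\theta+1$.
\end{lem}

The second is a metric form of weak PFR.

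\begin{lem}\label{lem:outer}
For $U$ in $\R^k$ there is a subspace $V$ with $\dim V\le16\DD(U)$ such that the orthogonal projection $\pi$ onto $V^\perp$ has $\HH(\pi U)\le8\DD(U)+1$.
\end{lem}

The Brunn--Minkowski hypothesis enters through the next lemma.

\begin{lem}\label{lem:PL}
Let $A,B\subset\R^k\times G$ be compact, of positive measure, with $|A+B|\le2^kL\sqrt{|A||B|}$. Let $X,X'$ be independent and uniform on $A,B$. For every linear $T:\R^k\to\R^m$,
\[ \HH(TX+TX')-\tfrac12\HH(TX)-\tfrac12\HH(TX')\le\log L+\tfrac34\big(\ld(TX)+\ld(TX')\big). \]
\end{lem}

For $\beta\ge0$, call $X$ \emph{$\beta$-convex} if $\DD(TX)\le\beta+3\ld(TX)$ for every linear map $T$. This property passes to linear images. By Lemma \ref{lem:PL}, the uniform distribution on the set in Theorem \ref{thm:split} is $(\log L)$-convex. We can now prove the entropic form of that theorem. Integer parts are taken coordinatewise.

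\begin{prop}\label{prop:split}
Let $X$ be regular and $\beta$-convex in $\R^k\times G$. After an invertible linear change of coordinates, $X=(U_1,X_1)$ with $U_1\in\R^{k-v}$ and $X_1\in\R^v\times G$, where $v\le100\beta$ and
\begin{equation}\label{eq:split}
H(\lfloor U_1\rfloor)\le bk,\qquad h(U_1\mid X_1)\ge-bk
\end{equation}
for an absolute constant $b$.
\end{prop}

\begin{proof}
We use induction on $k$. If $k\le100\beta$ take $v=k$. Otherwise, apply Lemma \ref{lem:inner} with $D=\beta+3k$ and $\theta=1/200$, and replace $X$ by $TX=(U,g)$. Then $h(X+Z)\le h(X)+O(k)$. By data processing and $\beta$-convexity,
\[ \DD(U)\le\DD(X)\le\frac{k}{100}+\frac{3k}{200}=\frac{k}{40}. \]
By Lemma \ref{lem:outer}, after a rotation $X=(U_1,X_1)$, where the real part of $X_1$ has dimension at most $2k/5$ and $\HH(U_1)=O(k)$.

Let $Z_1$ be the component of $Z$ in the coordinates of $U_1$. Each coordinate of $\lfloor U_1\rfloor-\lfloor U_1+Z_1\rfloor$ is an integer with bounded second moment, so has entropy $O(1)$. Hence
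\[ H(\lfloor U_1\rfloor)\le I(U_1;U_1+Z_1)+H(\lfloor U_1\rfloor\mid U_1+Z_1)=O(k). \]
Also $h(X_1)+h(Z_1)\le h(X+Z_1)\le h(X+Z)$, so $h(U_1\mid X_1)\ge-O(k)$. Thus \eqref{eq:split} holds with some absolute constant $b_0$.

Now $X_1$ is regular and $\beta$-convex, so by induction it splits as $(U_2,X_2)$. We have $H(\lfloor(U_1,U_2)\rfloor)\le H(\lfloor U_1\rfloor)+H(\lfloor U_2\rfloor)$ and $h(U_1,U_2\mid X_2)=h(U_1\mid X_1)+h(U_2\mid X_2)$. This completes the induction with $b=2b_0$.
\end{proof}

\subsection{Organisation of the paper}

Section \ref{sec:prelim} contains the results that we quote and some examples. We prove Theorem \ref{thm:mono} in Section \ref{sec:mono}, and Lemmas \ref{lem:inner} and \ref{lem:outer} in Section \ref{sec:opt}. Section \ref{sec:split} proves Lemma \ref{lem:PL} and Theorem \ref{thm:split}. The remaining results of the introduction follow in Section \ref{sec:freiman}. We treat two summands in Section \ref{sec:two} and list open problems in Section \ref{sec:q}.

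\section{Preliminaries}\label{sec:prelim}

\subsection{Sumsets and covering}

We use two standard facts \cite{TV}, which hold for finite sets and for compact sets of positive measure in $\R^k\times G$. Suppose $|A+B|\le K|B|$. By Pl\"unnecke's inequality the $j$-fold sumset of $A$ has measure at most $K^j|B|$. By Ruzsa covering, $A$ is covered by at most $K$ translates of $B-B$.

The Pr\'ekopa--Leindler inequality states that if $f,f',\chi\ge0$ are measurable on $\R^k$ and $\chi(u+u')\ge\sqrt{f(u)f'(u')}$ for all $u,u'$, then $\int\chi\ge2^k(\int f\int f')^{1/2}$.

We also need Green's removal lemma \cite{Gre}. For every $\eps>0$ there is $\delta>0$ with the following property. If subsets $A_1,A_2,A_3$ of an abelian group of order $n$ have at most $\delta n^2$ solutions to $a_1+a_2=a_3$, then all solutions can be destroyed by deleting at most $\eps n$ elements from each set.

\subsection{Progressions}

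For a convex coset progression $P=H+\phi(C\cap\Z^r)$ write $P_j=H+\phi(jC\cap\Z^r)$. Then $P_i\pm P_j\subset P_{i+j}$. Covering $jC$ by translates of $C/2$ gives $\#P_j\le(4j+1)^r\#P$.

We quote three forms of Freiman's Theorem.

\begin{thm}[Freiman; see \cite{Bil}]\label{thm:Fre}
If $A\subset\Z$ has $\#(A+A)\le K\#A$, there are $N=O_K(1)$, a box $B\subset\Z^N$ with $\#B=O_K(\#A)$, and a homomorphism $\phi:\Z^N\to\Z$, injective on $B+B$, such that $A$ lies in a translate of $\phi(B)$.
\end{thm}

\begin{thm}[Raghavan \cite{Rag}]\label{thm:Rag}
Let $A$ be a finite subset of an abelian group with $\#(A+A)\le K\#A$. For some $r=O(\log3K\log\log3K)$, the set $A$ is covered by $e^r$ translates of a convex coset progression of dimension at most $r$ and size at most $e^r\#A$.
\end{thm}

\begin{thm}[van Hintum and Keevash {\cite[Theorem 4.1]{HK}}]\label{thm:HK}
If $A\subset\R^v$ has $|A+A|\le(2^{v+d+1}-\eps)|A|$, then $A\subset F+P+Q$ for a $d$-GAP $P$ and a parallelotope $Q$ with $\#F+\#P\cdot|Q|/|A|=O_{v,d,\eps}(1)$.
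\end{thm}

\subsection{Gaussian observations}

For $X=(U,g)$ let $\Gamma=\Cov(U\mid X+Z)$, so that $M=\E\Gamma$. Differentiating Bayes' formula shows that $\Gamma$ is the Jacobian matrix of $y\mapsto\E[U\mid X+Z=(y,g)]$.

For $S\succ0$ put $E(S)=\E\Cov(U\mid S^{1/2}X+Z)$. Both $E(S)$ and $\HH(S^{1/2}X)$ are smooth in $S$. Their derivatives at $\mathrm{Id}$ in direction $R$ are $-\E[\Gamma R\Gamma]$ and $\frac12\tr(RM)$ respectively. These are the standard identities of \cite{GSV,PP}, applied conditionally on $g$. Since $\ld(S^{1/2}X)=\tr(SE(S))$, for $X_t=(\mathrm{Id}+tR)^{1/2}X$ we obtain
\begin{equation}\label{eq:deriv}
\frac{d}{dt}\HH(X_t)\Big|_{0}=\tfrac12\tr(RM),\qquad
\frac{d}{dt}\ld(X_t)\Big|_{0}=\tr\big(R(M-\E\Gamma^2)\big).
\end{equation}
The derivative of $\HH(\sqrt t X)$ is $\frac12\tr E(t\,\mathrm{Id})$, which is non-increasing in $t$. Therefore
\begin{equation}\label{eq:two}
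\ld(\sqrt2X)\le2\ld(X),\qquad \HH(\sqrt2X)\le\HH(X)+\tfrac12\ld(X).
\end{equation}

\subsection{Examples}

\begin{exmp}[Cube and isolated points]
As in \cite{HK}, add $2^{k-1}$ widely separated points to the unit cube. The doubling is $\frac32\cdot2^k$. If boundedly many translates of a parallelotope of bounded volume cover the cube, then that parallelotope has bounded diameter. So Corollary \ref{cor:rank} needs exponentially many translates even when $d=0$.
\end{exmp}

\begin{exmp}[An arbitrary set of integers]\label{ex:PFR}
If $A_1\subset\Z$ has doubling $2^s$, then $A=A_1\times\{0\}\subset\Z^2$ satisfies the hypothesis of Theorem \ref{thm:cube} with $d=1$ and $v_1=(0,1)$. Likewise $A_1+[0,\frac12]$ satisfies that of Theorem \ref{thm:R} with $k=1$. Replacing $s\log s$ by $s$ in either theorem would therefore prove PFR (in the second case, take the integer points of the cover as in Section \ref{sec:lattice}). Conversely, using PFR in place of Theorem \ref{thm:Rag} gives this improvement of Theorem \ref{thm:R}.
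\end{exmp}

\section{Monotonicity}\label{sec:mono}

The idea is to estimate the same noise from two independent copies of $X$. The two errors are correlated only through a function of the noise, and the non-linear part of that function satisfies the Gaussian Poincar\'e inequality with half the usual constant.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
Write $M_2=M(X+X')$ and
\begin{gather*}
e_1=Z-\E[Z\mid X+Z],\qquad e_2=Z-\E[Z\mid X'+Z],\\
e=Z-\E[Z\mid X+X'+Z].
\end{gather*}
These have covariance matrices $M$, $M$ and $M_2$. The error $e_1$ is orthogonal to every function of $(X+Z,X')$, so $\E[ee_1^{\top}]=\E[Ze_1^{\top}]=M$. The same holds for $e_2$. Given $Z$, the errors $e_1,e_2$ are independent with a common mean $\varphi(Z)$. Hence $\E[e_1e_2^{\top}]=N$, where $N=\E[\varphi\varphi^{\top}]$. Expanding the covariance of $e-\frac12(e_1+e_2)$ gives
\begin{equation}\label{eq:proj}
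M_2\succeq\tfrac32M-\tfrac12N.
\end{equation}

As $e_1=\E[U\mid X+Z]-U$, the Jacobian matrix of $\varphi$ is $\E[\Gamma\mid Z]$. Fix a vector $a$ and let $f=\langle a,\varphi\rangle$, which has mean zero. If $w_j$ is the squared norm of its Hermite component of degree $j$, then
\[ \E f^2=\sum_{j\ge1}w_j\le\tfrac12w_1+\tfrac12\sum_{j\ge1}jw_j=\tfrac12|\E\nabla f|^2+\tfrac12\E|\nabla f|^2. \]
Here $\E\nabla f=Ma$, and $\E|\nabla f|^2\le\E|\Gamma a|^2$ by Jensen's inequality. Thus $N\preceq\frac12(M^2+\E\Gamma^2)$, and \eqref{eq:proj} gives
\[ 4(M_2-M)-(M-\E\Gamma^2)\succeq M-M^2. \]
By \eqref{eq:deriv}, applied to $X$ and to $X+X'$, the derivative of $\Psi(X_t)$ is the trace of $R$ times the left hand side. This proves the first assertion.

It follows that $\Psi(\sqrt tX)$ is non-decreasing in $t>0$. As $\DD\ge0$ and $\ld(\sqrt tX)\to0$ when $t\to0$, we obtain $\Psi(X)\ge0$.
\end{proof}

\section{Choosing the resolution}\label{sec:opt}

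In both proofs we optimise over matrices $S\succ0$. For a unit vector $a$, \emph{varying along $a$} means replacing $S$ by $S^{1/2}(\mathrm{Id}+taa^{\top})S^{1/2}$. At $t=0$, the derivative of $\log\det S$ is $1$, and those of $\HH$ and $\Psi$ are governed by \eqref{eq:deriv} and Theorem \ref{thm:mono}, applied to $S^{1/2}X$ with $R=aa^{\top}$.

\subsection{Adding noise}

\begin{proof}[Proof of Lemma \ref{lem:inner}]
For small $\eta>0$ consider
\[ \Phi(S)=h(X+S^{-1/2}Z)+\frac{1}{2\theta}\Psi(S^{1/2}X)+\eta\tr S. \]
The first term equals $\HH(S^{1/2}X)+h(Z)-\frac12\log\det S$, and the second lies in $[0,4D/\theta]$. So $\Phi(S)$ is at least both $h(X)+\eta\tr S$ and $h(Z)-\frac12\log\det S$. Hence $\Phi$ attains its minimum at some $S\succ0$.

Since $X$ is regular, $h(X+\sigma Z)\to h(X)$ as $\sigma\to0$. For $\eta$ small enough the minimum is therefore at most $h(X)+4D/\theta+1$. This gives the entropy bound for $T=S^{1/2}$.

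Now vary along an eigenvector $a$ of $M(TX)$ with eigenvalue $\mu\in[0,1]$. The derivative of $\Phi$ vanishes, so
\[ 0\ge\frac{\mu-1}{2}+\frac{\mu(1-\mu)}{2\theta}+\eta\,a^{\top}Sa. \]
Thus $(1-\mu)(\mu-\theta)<0$, so $\mu<\theta$. Summing over eigenvalues gives $\ld(TX)\le\theta k$.
\end{proof}

\subsection{Removing noise}

\begin{proof}[Proof of Lemma \ref{lem:outer}]
For $0\prec S\preceq\mathrm{Id}$, data processing gives $\DD(S^{1/2}U)\le\DD(U)$. On this set consider
\[ \Phi(S)=\Psi(S^{1/2}U)-\HH(S^{1/2}U)+\eta\log\det S. \]
As $\Phi(S)\le8\DD(U)+\eta\log\det S$, the maximum is attained at some $S$. Testing a small multiple of the identity, and then taking $\eta>0$ small, shows that it is at least $-1$. Hence $\HH(S^{1/2}U)\le8\DD(U)+1$.

Let $V$ be the span of the eigenvectors of $S$ with eigenvalue less than $1$. Then $\pi S^{1/2}=\pi$, so $\HH(\pi U)\le\HH(S^{1/2}U)$, as required.

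For a unit vector $a\in V$ we may vary along $a$ with either sign of $t$. With $M=M(S^{1/2}U)$ this gives
\[ 0\ge a^{\top}(M-M^2)a-\tfrac12a^{\top}Ma+\eta. \]
So the quadratic form $M^2-\frac12M$ is positive definite on $V$. By the min-max principle, $M$ has at least $\dim V$ eigenvalues greater than $\frac12$. Therefore $\dim V\le2\ld(S^{1/2}U)\le16\DD(U)$.
\end{proof}

\begin{rmk}
Let $U$ be uniform on a finite set $A\subset\R^k$ of doubling $K$. Apply Lemma \ref{lem:outer} to $\tau U$, and let $\tau\to\infty$ along a sequence for which the subspaces converge. The limit $V$ has $\dim V\le16\log K$ and $H(U\bmod V)\le8\log K+1$, so some translate of $V$ contains at least $\#A/(eK^8)$ points of $A$. This is the weak PFR theorem of \cite{GGMT,GMT}, obtained without passing through finite fields.
\end{rmk}

\section{Splitting}\label{sec:split}

\subsection{Local dimension controls doubling}

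\begin{proof}[Proof of Lemma \ref{lem:PL}]
Put $T_1=\sqrt2T$. Let $Y=T_1X+Z$ and $Y'=T_1X'+Z'$, with independent standard Gaussians $Z,Z'$ in $\R^m$, and let $p,p'$ be their densities. Write $\gamma_j$ for the density of $\sqrt jZ$, and $A^g\subset\R^k$ for the slice of $A$ over $g\in G$. Then
\[ q(y,g)=\frac1{|A+B|}\int_{(A+B)^g}\gamma_2(y-T_1w)\,dw \]
is a probability density on $\R^m\times G$.

Fix values $Y=(y,g)$ and $Y'=(y',g')$. Let $\bar z,\bar z'$ be the conditional means of $Z,Z'$, and $\Gamma,\Gamma'$ their conditional covariances. For all $z,z'\in\R^m$ we have $\langle z,z'\rangle\le\psi(z)+\psi'(z')$, where
\[ \psi(z)=\tfrac12\langle\bar z,\bar z'\rangle+\langle z-\bar z,\bar z'\rangle+\tfrac12|z-\bar z|^2 \]
and $\psi'$ is defined symmetrically. Hence
\[ \gamma_2(z+z')\ge2^{-m/2}\sqrt{\gamma_1(z)e^{-\psi(z)}\,\gamma_1(z')e^{-\psi'(z')}}. \]
We substitute $z=y-T_1u$ for $u\in A^g$ and $z'=y'-T_1u'$ for $u'\in B^{g'}$. By Jensen's inequality for the conditional law of $X$,
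\[ \int_{A^g}\gamma_1(z)e^{-\psi(z)}\,du\ge|A|\,p(Y)\exp\big(-\tfrac12\langle\bar z,\bar z'\rangle-\tfrac12\tr\Gamma\big), \]
and similarly for $B$. The Pr\'ekopa--Leindler inequality now gives
\begin{align*}
-\log q(Y+Y')\le{}&\log L+\tfrac m2\log2-\tfrac12\log\big(p(Y)p'(Y')\big)\\
&+\tfrac12\langle\bar z,\bar z'\rangle+\tfrac14(\tr\Gamma+\tr\Gamma').
\end{align*}
Take expectations. The left hand side becomes at least $h(Y+Y')$, which equals $h(TX+TX'+Z)+\frac m2\log2$. The inner product has mean zero, as $\bar z,\bar z'$ are independent and centred. Thus
\begin{align*}
\HH(TX+TX')\le{}&\log L+\tfrac12\big(\HH(T_1X)+\HH(T_1X')\big)\\
&+\tfrac14\big(\ld(T_1X)+\ld(T_1X')\big),
\end{align*}
and the lemma follows from \eqref{eq:two}.
\end{proof}

\subsection{From entropy to covering}

For $A\subset\R^{k-v}\times(\R^v\times G)$, write $\pi A$ for its projection to $\R^{k-v}$ and $A_w$ for its section over $w$.

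\begin{lem}\label{lem:cover}
Suppose $A$ is compact, $0<|A+A|\le e^{bk}|A|$, and the uniform variable $(U_1,X_1)$ on $A$ satisfies \eqref{eq:split}. If $|A_w|\ge\eps|A|/|\pi A|$, then $|A_w|\le e^{O(bk)}|A|$ and $A$ is covered by $e^{O(bk)}/\eps$ translates of $[-1,1]^{k-v}\times(A_w-A_w)$.
\end{lem}

\begin{proof}
As $h(U_1)\le H(\lfloor U_1\rfloor)$, we have $h(X_1\mid U_1)\ge\log|A|-bk$. So some section $A_{w_0}$ has measure at least $e^{-bk}|A|$. Since $|\pi A|\,|A_{w_0}|\le|A+A|$, we deduce $|\pi A|\le e^{2bk}$.

Also $h(U_1\mid X_1,\lfloor U_1\rfloor)\ge-2bk$. So there are a point $x$ and a compact subset $J$ of a unit cube with $|J|\ge e^{-2bk}$ and $J\times\{x\}\subset A$. A translate of $J\times A_w$ lies in $A+A$, which gives $|A_w|\le e^{3bk}|A|$. By Pl\"unnecke's inequality,
\[ |A+(J\times A_w)|\le|A+A+A|\le e^{3bk}|A|\le\eps^{-1}e^{7bk}|J\times A_w|. \]
Ruzsa covering completes the proof.
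\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
If $k\le100\log L$ take $A_0=A$. Otherwise $|A+A|\le e^k|A|$, and we use the coordinates given by Proposition \ref{prop:split} with $\beta=\log L$. As $A_w+A_w\subset(A+A)_{2w}$,
\[ \int|A_w+A_w|\,dw\le2^{v-k}|A+A|\le2^vL|A|. \]
The sections with $|A_w|\ge\eps|A|/|\pi A|$ carry measure at least $(1-\eps)|A|$. One of them therefore has $|A_w+A_w|\le(1-\eps)^{-1}2^vL|A_w|$. Take it as $A_0$ and apply Lemma \ref{lem:cover}.
\end{proof}

\section{Freiman theorems}\label{sec:freiman}

\subsection{Euclidean space}

We prove Theorem \ref{thm:R} more generally for compact $A\subset\R^k\times G$, with $P$ a convex coset progression.

\begin{proof}[Proof of Theorem \ref{thm:R}]
Apply Theorem \ref{thm:split} with $L=2^s$ and $\eps=1/2$. Then $v=O(s)$ and $A_0$ has doubling $e^{O(s)}$. Let $A_\eta$ be the set of $x\in\eta\Z^v\times G$ for which $x+[0,\eta]^v$ meets $A_0$. By compactness, for small $\eta$ we have
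\[ |A_0|\le\eta^v\#A_\eta\le2|A_0|,\qquad \eta^v\#(A_\eta+A_\eta)\le2|A_0+A_0|. \]
Theorem \ref{thm:Rag} gives $A_\eta\subset F_0+P$ with parameter $r=O(s\log s)$. Hence
\[ A_0-A_0\subset(F_0-F_0)+P_2+[-\eta,\eta]^v. \]
So $A$ is covered by $e^{O(k+r)}$ translates of $P_2+Q$, where $Q=[-1,1]^{k-v}\times[-\eta,\eta]^v$. Finally, $\#P_2\cdot|Q|\le e^{O(k+r)}|A_0|\le e^{O(k+r)}|A|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Apply Theorem \ref{thm:split} with $\eps/4$ in place of $\eps$. Then $v\le100(d+1)$ and $|A_0+A_0|\le(2-\eps/2)2^{v+d}|A_0|$. If $v=0$ we are done. Otherwise, cover $A_0$ using Theorem \ref{thm:HK}, whose constants now depend only on $d$ and $\eps$, and take differences as above.
\end{proof}

\subsection{Lattices}\label{sec:lattice}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Let $\Lambda=\langle v_1,\dots,v_d\rangle$ and $G=\Z^N/\Lambda$. Choose a homomorphism $\rho:\Z^N\to\R^d$ taking $v_1,\dots,v_d$ to the standard basis, and put $\iota(z)=(\rho(z),z+\Lambda)$. Every point of $\R^d\times G$ is uniquely of the form $\iota(z)+u$ with $z\in\Z^N$ and $u\in[0,1)^d$. So $\tilde A=\iota(A)+[0,1]^d$ has
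\[ |\tilde A|=\#A,\qquad |\tilde A+\tilde A|=\#(A+A+C). \]
By the previous subsection, $\tilde A\subset F+P+Q$ with the bounds of Theorem \ref{thm:R}. Here $P=H+\phi(C_0\cap\Z^r)$ with $r=O(s\log s)$, and the finite subgroup $H$ lies in $G$. The points of $A$ that $\iota$ maps into one translate of $P+Q$ have their differences in
\[ P'=\{z\in\Z^N:\iota(z)\in P_2+2Q\}. \]
So $A$ is covered by $\#F$ translates of $P'$.

To see that $P'$ is a convex progression, write $\phi=(\phi_\R,\phi_G)$ and let
\[ \Delta=\{(z,\lambda)\in\Z^N\times\Z^r:(z+\Lambda)-\phi_G(\lambda)\in H\}. \]
The projection of $\Delta$ to $\Z^r$ is onto, and its kernel contains $\Lambda$ with finite index. Thus $(z,\lambda)\mapsto(\rho(z)-\phi_\R(\lambda),\lambda)$ identifies $\Delta$ with a lattice in $\R^{d+r}$. The set $P'$ is the image under $(z,\lambda)\mapsto z$ of the lattice points in $2Q\times2C_0$.

Finally, $[0,1]^d$ lies in a translate of $\tilde A$, so
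\begin{align*}
\#P'&\le|P_2+2Q+[0,1]^d|\\
&\le\#F\cdot\#P_3\cdot|3Q|\le e^{O(d+r)}\#A. \qedhere
\end{align*}
\end{proof}

\subsection{Non-degenerate sets}

It remains to find $d$ independent directions in which the sumset is almost invariant. We use removal to restrict to popular sums, as in \cite{Sha}, and then Bogolyubov's Fourier argument.

\begin{proof}[Proof of Theorem \ref{thm:Z}]
Let $K=2^{d+s}$. By Theorem \ref{thm:Fre}, we may lift $A$ to a box $\prod_{i\le N}\{0,\dots,\ell_i-1\}$ of size $O_K(\#A)$ without changing its doubling. It suffices to cover the lift, which we also call $A$. Order the sides so that $\ell_1\ge\dots\ge\ell_N$. The box is a union of $\prod_{i\ge d}\ell_i$ translates of a $(d-1)$-GAP. So for large $t$, non-degeneracy gives $N\ge d$ and $\ell_d\ge t^{1/N}$.

Regard $A$ as a subset of $\prod_i\Z/3\ell_i\Z$, a group of order $n=O_K(\#A)$. Choose $\eps=\eps(d,s)>0$ with $2^{d+2}\eps n\le\#A$, and let $\delta$ be given by the removal lemma. Put
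\[ f(x)=n^{-1}\#\{(a,a')\in A^2:a+a'=x\},\qquad S=\{x:f(x)\ge\delta\}. \]
Apply removal to $A$, $A$ and the complement of $S$. We obtain $A'\subset A$ with $\#A'\ge\#A/2$ and $\#((A'+A')\setminus S)\le\eps n$.

Choose $\eta>0$ with $5\eta^2\le\eps\delta^2$. At most $\eta^{-2}$ characters $\chi$ have normalised Fourier coefficient $|\widehat{1_A}(\chi)|\ge\eta$. By Dirichlet's principle, for each $i\le d$ there is an integer $1\le q_i\le O_{d,\eta}(1)$ such that $v_i=q_ie_i$ satisfies $|\chi(v_i)-1|\le\eta/d$ for all these characters, where $e_i$ is the $i$th basis vector. For large $t$ we have $q_i\le\ell_i$. Let $C$ be as in Theorem \ref{thm:cube}. For $c\in C$,
\[ \E_x|f(x+c)-f(x)|^2=\sum_\chi|\widehat{1_A}(\chi)|^4|\chi(c)-1|^2\le5\eta^2. \]
So at most $\eps n$ points $x\in S$ have $x+c\notin A+A$. It follows that
\[ \#(A'+A'+C)\le\#(A+A)+2^{d+1}\eps n\le2^{d+s+2}\#A'. \]
None of these sums wraps around, so the same inequality holds in $\Z^N$.

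Theorem \ref{thm:cube} gives $A'\subset F+P$ with the required bounds. By Ruzsa covering, $A$ is covered by $2K$ translates of $A'-A'\subset(F-F)+P_2$, which completes the proof.
\end{proof}

\section{Summing distinct sets}\label{sec:two}

The method also gives an inverse theorem for the Brunn--Minkowski inequality with two summands.

\begin{thm}
Let $A,B\subset\R^k$ have $|A|=|B|$ and $|A+B|\le2^{k+s}|A|$ with $s\ge2$. Then $A\cup B\subset F+P+Q$, with $F,P,Q$ as in Theorem \ref{thm:R}.
\end{thm}

\begin{proof}
By Ruzsa covering it suffices to cover $A$. By Pl\"unnecke's inequality, $A$ has doubling at most $4^{k+s}$. If $k\le200s$, use the proof of Theorem \ref{thm:R} with $A_0=A$. So assume $k>200s$.

Let $X,X'$ be independent and uniform on $A,B$, and let $W=X+X'$. Adding an independent summand cannot decrease $\ld$, and cannot increase the information that a noisy sum carries about another summand. Hence, by Lemma \ref{lem:PL},
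\[ \DD(TW)\le2\HH(TW)-\HH(TX)-\HH(TX')\le2s+3\ld(TW). \]
So Proposition \ref{prop:split} applies to $W$, with $v\le200s$. In the resulting coordinates write $X=(U_1,X_1)$ and $X'=(U_1',X_1')$. Then
\begin{gather*}
H(\lfloor U_1\rfloor)\le H(\lfloor U_1+U_1'\rfloor)+k=O(k),\\
h(X_1)\le h(X_1+X_1')\le h(W)+O(k)\le h(X)+O(k).
\end{gather*}
Thus Lemma \ref{lem:cover} applies to $A$, with a larger absolute constant $b$.

Apply the Pr\'ekopa--Leindler inequality to the functions $|A_w|$ and $|B_{w'}|$, set to zero where they are below $|A|/(2|\pi A|)$ and $|B|/(2|\pi B|)$ respectively. Each has integral at least $|A|/2$. So there are sections above these thresholds with
\[ |A_w+B_{w'}|\le2^{v+s+2}\sqrt{|A_w||B_{w'}|}. \]
By Pl\"unnecke's inequality, $A_w$ has doubling $e^{O(s)}$. We conclude as in Theorem \ref{thm:R}, with $A_0=A_w$.
\end{proof}

\section{Questions and directions}\label{sec:q}

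Our argument removes every dimension in which Gaussian noise can be added. It gives no information about a set of integers that is a projection of a high-dimensional convex progression with short sides, as we have no way to find the lattice from the set. This is the obstacle to proving the full conjecture by this method. A first step would be to make the non-degeneracy threshold efficient.

\begin{qn}
Does Theorm \ref{thm:Z} hold with $t=e^{O(d+s\log s)}$?
\end{qn}

The factors $e^{O(k)}$ are unavoidable for exact covering, and for approximation by parallelotopes. They may disappear if we use general convex bodies and capture only part of the set. The following would be a counterpart for large doubling of the dimension-free stability conjecture at the end of \cite{HK}.

\begin{qn}
Suppose $A\subset\R^k$ has $|A+A|\le2^kL|A|$. Are there a convex body $Q$ and a convex progression $P$ of dimension $O(\log2L)$ such that $\#P\cdot|Q|\le|A|$ and $|A\cap(P+Q)|\ge c_L|A|$, where $c_L>0$ is independent of $k$?
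\end{qn}

\end{document}
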